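\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\im}{\sqrt{-1}}
\newcommand{\pp}{\partial\bar\partial}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
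\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\begin{center}
{\LARGE\bf A sharp comparison theorem for rational curves on compact K\"ahler manifolds with positive holomorphic sectional curvature\par}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\noindent{\bf Abstract.} We prove a sharp quantitative form of Yau's conjecture on positive holomorphic sectional curvature. If a compact K\"ahler manifold of dimension $n$ has holomorphic sectional curvature at least $2$, the value for the Fubini--Study metric, then any $k$ of its points can be interpolated by a tree of rational curves of area at most $2\pi nk/(n+1)$. In particular, any $n+1$ points lie on a connected union of rational curves of area at most $2\pi n$, and only $\PP^n$ needs this much area. Any two points are joined by a rational chain of area less than $4\pi$, in every dimension. The proof rests on a quantitative version of the Campana--Demailly--Peternell criterion, which is asymptotically optimal for all rational homogeneous manifolds. We also obtain projectivity, rational connectedness and an area bound when only the integral of the minimal holomorphic sectional curvature is positive. This answers a question of Fan, Wang, Yang and Yau.

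\medskip
\noindent{\bf AMS Mathematics Subject Classification.} 53C55, 14M22, 32Q10\\
{\bf Keywords and phrases.} Holomorphic sectional curvature, rational connectedness, comparison theorem, stable maps

\section{Introduction}

Rational connectedness, the property that any two points of a projective manifold lie on a rational curve, is closely tied to positive curvature. Let $(M,\omega)$ be a compact connected K\"ahler manifold of dimension $n\ge1$, with $\omega=\im g_{i\bar j}dz^i\wedge d\bar z^j$ and holomorphic sectional curvature $H_\omega(v)=R(v,\bar v,v,\bar v)/|v|^4$. Our model is $\PP^n$ with the metric $\omega_{FS}=\im\pp\log(1+|z|^2)$, for which $H_{\omega_{FS}}\equiv2$ and a line has area $2\pi$. The starting point of the subject is the following conjecture.

\begin{conjecture}[{Yau \cite[Problem 47]{Yau}}]\label{yau}
A compact K\"ahler manifold with $H_\omega>0$ is projective and rationally connected.
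\end{conjecture}

It was proved by Heier and Wong \cite{HW} for projective manifolds and by Yang \cite{Yang} in general. S.~Zhang and X.~Zhang \cite{ZZ} weakened the hypothesis to quasi-positivity, and Matsumura \cite{Mat22,Mat25} described the structure of manifolds with $H_\omega\ge0$. In the converse direction, S.~Zhang \cite{Zh} constructed metrics with $H_\omega>0$ on all rational surfaces.

The proofs of Conjecture \ref{yau} derive a contradiction from a positive-dimensional base of the maximal rationally connected fibration. They give no information on the size of the curves that join two points. Other invariants are known to obey sharp bounds when $H_\omega\ge2$. The diameter is at most that of $\PP^n$ by Tsukamoto \cite{Tsu}, and so is the volume by the recent work of Datar and Seshadri \cite{DS}. Optimal bend-and-break \cite{JLR1}, combined with Berger's averaging formula, gives a rational curve of area at most $2\pi$ through a \emph{single} prescribed point. See \cite{DGX,LSWZ} for analytic constructions of rational curves with area bounds of this type. One is led to the following problem.

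\begin{problem}\label{prob}
Suppose $H_\omega\ge2$. How much area is needed to join prescribed points of $M$ by rational curves? Is $\PP^n$ the extremal case?
\end{problem}

Put $w=[\omega]/2\pi\in H^{1,1}(M,\R)$. For a map $f:\Sigma\to M$ from a compact curve, write
$$\deg f=w\cdot f_*[\Sigma]=\frac1{2\pi}\int_\Sigma f^*\omega .$$
A \emph{rational tree} is a connected nodal curve of arithmetic genus zero.

\begin{definition}\label{defD}
Let $k\ge2$, let $z_1,\dots,z_k\in\PP^1$ be distinct, and let $x_1,\dots,x_k\in M$. An \emph{interpolant} of these data is a morphism $(u,f):\Sigma\to\PP^1\times M$ from a rational tree, such that $u$ has degree one and the image contains every $(z_i,x_i)$. Its degree is $\deg f$. We denote by $D_k(M,\omega)\in[0,\infty]$ the least number such that all data have an interpolant of at most this degree.
\end{definition}

The least number exists because curves of bounded area represent only finitely many homology classes. When $\Sigma$ is irreducible, an interpolant is simply a map $f:\PP^1\to M$ with $f(z_i)=x_i$. In general $f(\Sigma)$ is a connected union of rational curves containing all the $x_i$, unless it is a point. Our first main result answers Problem \ref{prob}.

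\begin{theorem}\label{main}
Let $(M,\omega)$ be a compact K\"ahler manifold of dimension $n$ with $H_\omega\ge2$. Then
$$D_k(M,\omega)\le\frac{nk}{n+1}\qquad\text{for all }k\ge2 .$$
Moreover:
\begin{itemize}
\item[(1)] $D_k(\PP^n,\omega_{FS})=\lfloor nk/(n+1)\rfloor$, so the bound is attained whenever $n+1$ divides $k$.
\item[(2)] If $(M,\omega)$ is not holomorphically isometric to $(\PP^n,\omega_{FS})$, then there is $\varepsilon>0$ such that $D_k(M,\omega)\le\big(\frac n{n+1}-\varepsilon\big)k$ for all $k\ge2$.
\end{itemize}
\end{theorem}

The cases $k=n+1$ and $k=2$ give a Bonnet--Myers theorem in which rational curves take the place of geodesics.

\begin{corollary}\label{cor}
Let $(M,\w)$ be as in Theorem \ref{main}.
\begin{itemize}
\item[(1)] Any $n+1$ points of $M$ lie on a connected union of rational curves of total area at most $2\pi n$. The constant $2\pi n$ can be lowered if and only if $(M,\omega)$ is not holomorphically isometric to $(\PP^n,\omega_{FS})$.
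\item[(2)] Any two points of $M$ are joined by a chain of rational curves of total area at most $4\pi n/(n+1)<4\pi$.
\end{itemize}
\end{corollary}

\begin{remark}
The curves we construct may be reducible, and we do not claim the same bounds for irreducible ones. The constant in Corollary \ref{cor}(2) cannot be lowered below $2\pi$, as $\PP^n$ shows. We do not know whether $2\pi$ always suffices for two points.
\end{remark}

Theorem \ref{main} is deduced from a statement that does not mention curvature. Write $T_M$ and $\Omega_M$ for the holomorphic tangent and cotangent bundles, and set
\begin{equation}\label{tau}
\tau(M,\omega)=\inf\Big\{\frac tm\ :\ \cL\subset\Omega_M^{\otimes m}\text{ is invertible and }c_1(\cL)+tw\text{ is pseudo-effective}\Big\},
\end{equation}
where $m\ge1$ and $t\in\R$. The inclusion $K_M\subset\Omega_M^{\otimes n}$ shows that $\tau(M,\omega)<+\infty$. The following is our second main result.

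\begin{theorem}\label{crit}
Let $(M,\omega)$ be a compact K\"ahler manifold with $\tau=\tau(M,\omega)>0$. Then $M$ is projective and rationally connected, and
$$D_k(M,\omega)\le k/\tau\qquad\text{for all }k\ge2 .$$
If in addition $T_M$ is globally generated, then $D_k(M,\omega)\ge(k-1)/\tau$.
\end{theorem}

\begin{remark}
Let $A$ be an ample line bundle on $M$. Campana, Demailly and Peternell \cite{CDP} proved that $M$ is rationally connected if and only if there is $C_A>0$ with $H^0(M,\Omega_M^{\otimes m}\otimes A^{\otimes l})=0$ for all positive integers $m,l$ with $m\ge C_Al$. This vanishing gives $\tau\ge1/C_A$ for $w=c_1(A)$. Indeed, if $c_1(\cL)+tw$ is pseudo-effective and $t<m/C_A$, then $c_1(\cL)+t'w$ is big for a positive rational $t'\in(t,m/C_A)$, and a section of a multiple contradicts the vanishing. Thus Theorem \ref{crit} gives the constant in their criterion a geometric meaning: any $k$ points lie on a connected union of rational curves of $A$-degree at most $C_Ak$.
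\end{remark}

We next weaken the curvature hypothesis. Let $\kappa(x)$ be the minimum of $H_\omega$ over the nonzero vectors at $x$, and let $\bar\kappa=\int_M\kappa\,\omega^n/\int_M\omega^n$. Fan, Wang, Yang and Yau posed the following question.

\begin{problem}[{\cite[Problem 5.10(1)]{FWYY}}]\label{fwyy}
Is a compact K\"ahler manifold with $\bar\kappa>0$ projective and rationally connected?
\end{problem}

Our third result gives an affirmative answer with an area bound. The curvature is allowed to change sign, and the quasi-positive case of \cite[Theorem 1.5]{ZZ} is included.

\begin{theorem}\label{integral}
If $\bar\kappa>0$, then $M$ is projective and rationally connected, and $D_k(M,\omega)\le nk/\bar\kappa$ for all $k\ge2$.
\end{theorem}

The method also applies to Ricci curvature and to Hermitian metrics. Following Yang and Zheng \cite{YZ}, a Hermitian metric $h$ has real bisectional curvature $B_h\ge\beta$ if its Chern curvature satisfies $\sum_{i,j} R^h_{i\bar ij\bar j}a_ia_j\ge\beta\sum_i a_i^2$ for all unitary frames and all $a_i\ge0$. Part (2) below makes the rational connectedness in \cite[Theorem 1.12]{ZZ} effective.

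\begin{theorem}\label{herm}
Let $(M,\omega)$ be a compact K\"ahler manifold of dimension $n$, and let $k\ge2$.
\begin{itemize}
\item[(1)] If $\Ric(\omega)\ge(n+1)\omega$, then $D_k(M,\omega)\le nk/(n+1)$.
\item[(2)] If $M$ carries a Hermitian metric $h$ with $\omega\le\omega_h$ and $B_h\ge\beta>0$, then $D_k(M,\omega)\le nk/\beta$.
\end{itemize}
\end{theorem}

Let us describe the proof of Theorem \ref{crit} and its sources. By maximizing a volume, we first find a curve $C\to M$ along which the minimal slope of $T_M$, divided by the degree, is almost $\tau$ or larger. The estimate used there is modelled on the orthogonality estimate of \cite{BDPP}. For qualitative statements on positive minimal slopes, see \cite{Cam,LZZ}. We then multiply the curve by Frobenius, as in \cite{Mori}, and lift it back to characteristic zero. This step follows Jovinelly, Lehmann and Riedl \cite{JLR2} (see also \cite{KST,Gou}), except that we keep track of the slope. The resulting maps, of large degree $d$, take arbitrary general values at about $\tau d$ points of $C$. Finally we let these points collide in groups of $k$. Each group produces an interpolant, and these interpolants share the degree $d$, so one of them has degree at most about $k/\tau$.

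That a curve with ample restricted tangent bundle forces rational connectedness is due to Bogomolov and McQuillan \cite{BM}; see also \cite{KST}. Rational chains are extracted from maps out of a fixed curve in \cite{Gou}. What is new here is the optimal degree bound and its relation to curvature. The argument uses neither the maximal rationally connected fibration nor a uniruledness criterion, so it also gives another proof of Conjecture \ref{yau}.

\medskip
Section \ref{pre} collects the results that we quote. Theorem \ref{crit} is proved in Section \ref{s3}. Section \ref{s4} contains the proofs of Theorem \ref{main}, Corollary \ref{cor} and Theorem \ref{herm}, and Section \ref{s5} that of Theorem \ref{integral}.

\section{Preliminaries}\label{pre}

\subsection{Pseudo-effective classes and volumes}
A real $(1,1)$-class on a compact K\"ahler manifold is pseudo-effective if it contains a closed positive current. On a projective manifold $X$, this agrees on $N^1(X)_\R$ with the algebraic notion \cite{BDPP}. We write $A\preceq B$ if $B-A$ is pseudo-effective. The next lemma is in \cite[\S2.2 and \S11.4]{Laz}.

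\begin{lemma}\label{vol}
Let $X$ be a projective manifold of dimension $n$. For classes in $N^1(X)_\R$ the following hold.
\begin{itemize}
\item[(1)] The volume is invariant under birational pull-back and increasing for $\preceq$, and $\vol(A)=A^n$ for nef $A$. If $A_i,B_i$ are nef and $A_i\preceq B_i$, then $A_1\cdots A_n\le B_1\cdots B_n$.
\item[(2)] (Siu's inequality) If $A,B$ are nef, then $\vol(A-B)\ge A^n-nA^{n-1}\cdot B$.
\item[(3)] (Fujita approximation) If $B$ is big and $\delta>0$, there are a birational morphism $\pi:X'\to X$ from a projective manifold and an ample rational class $H\preceq\pi^*B$ with $H^n>\vol(B)-\delta$.
\end{itemize}
\end{lemma}

\subsection{Slopes}
For an ample class $H$, the slope of a torsion-free sheaf $\cF$ of rank $r$ is $c_1(\cF)\cdot H^{n-1}/r$. For a vector bundle $E$, we write $\mu_{\max,H}(E)$ for the largest slope of a nonzero subsheaf and $\mu_{\min,H}(E)=-\mu_{\max,H}(E^*)$. On a curve we omit $H$. We denote by $\PP(E)$ the bundle of one-dimensional quotients.

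\begin{lemma}\label{slope}
Let $E$ be a vector bundle on a complex projective manifold $X$ of dimension $n$.
\begin{itemize}
\item[(1)] \textup{(\cite{MR})} Let $H$ be an ample rational class and $l$ sufficiently large and divisible. A general complete intersection curve $C$ of divisors of class $lH$ satisfies $\mu_{\min}(E|_C)=l^{n-1}\mu_{\min,H}(E)$.
\item[(2)] \textup{(\cite[Theorem 6.4.15]{Laz})} If $X$ is a curve and $\nu<\mu_{\min}(E)$ is rational, then $\cO_{\PP(E)}(1)-\nu F$ is ample, where $F$ is a fibre of $\PP(E)\to X$.
\item[(3)] \textup{(\cite[Theorem 4.2]{GKP})} For every ample real class $H$, we have $\mu_{\max,H}(E^{\otimes m})=m\,\mu_{\max,H}(E)$.
\end{itemize}
\end{lemma}

\subsection{Spaces of maps}
Let $C$ be a smooth projective curve and $X$ a smooth projective variety, both over a base scheme $S$. If $f$ is a morphism between their fibres over a point of $S$ and $H^1(f^*T_X)=0$, then $\Hom_S(C,X)\to S$ is smooth at $[f]$, with relative tangent space $H^0(f^*T_X)$; see \cite[\S I.2 and \S II.1]{Kol}. We also need the following facts from \cite[Theorems 1--3]{FP}.

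\begin{lemma}\label{stable}
Let $Y$ be a complex projective manifold and $\beta\in H_2(Y,\mathbb Z)$. The moduli space $\overline M_{g,N}(Y,\beta)$ of $N$-pointed stable maps of genus $g$ and class $\beta$ is projective. In particular, its evaluation map to $Y^N$ has closed image. If $g=0$ and $T_Y$ is globally generated, the maps with smooth domain are dense.
\end{lemma}

\subsection{Two curvature formulas}
The first is a weighted form of Berger's averaging formula. Compare Royden's lemma \cite{Roy}, which plays the same role in \cite{ZZ}.

\begin{lemma}\label{average}
Let $e_1,\dots,e_n$ be a unitary basis at a point $x$ of a K\"ahler manifold, let $a_i\ge0$, and suppose that $H_\omega\ge\kappa_0$ at $x$ for some $\kappa_0\in\R$. Then
$$\sum_{i,j}a_ia_jR_{i\bar ij\bar j}\ge\frac{\kappa_0}2\Big(\big(\sum_ia_i\big)^2+\sum_ia_i^2\Big).$$
If all $a_i$ are positive, equality holds only when $H_\omega\equiv\kappa_0$ at $x$.
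\end{lemma}

\begin{proof}
Let $v=\sum\sqrt{a_i}\,\zeta_ie_i$, where the $\zeta_i$ are independent standard complex Gaussian variables. The expectation of $\zeta_i\bar\zeta_j\zeta_k\bar\zeta_l$ is $\delta_{ij}\delta_{kl}+\delta_{il}\delta_{kj}$. Hence $R(v,\bar v,v,\bar v)$ has expectation $2\sum a_ia_jR_{i\bar ij\bar j}$, by the K\"ahler symmetries, and $|v|^4$ has expectation $(\sum a_i)^2+\sum a_i^2$. Both assertions follow from $R(v,\bar v,v,\bar v)\ge\kappa_0|v|^4$.
\end{proof}

\begin{lemma}\label{bochner}
Let $h$ be a Hermitian metric on $T_M$, and let $\sigma$ be a local holomorphic section of $\Omega_M^{\otimes m}$ with $\sigma(x)\ne0$. There are an $h$-unitary basis $e_i$ at $x$ and numbers $a_i\ge0$ with $\sum a_i=1$ such that
$$\partial_v\partial_{\bar v}\log|\sigma|_h^2\ge m\sum_ia_iR^h(v,\bar v,e_i,\bar e_i)\qquad\text{for all }v\in T_{M,x}.$$
If $\sigma(x)$ is a multiple of $e^1\wedge\dots\wedge e^m$ for a unitary coframe $e^i$, one can take the dual basis and $a_1=\dots=a_m=1/m$.
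\end{lemma}

\begin{proof}
The Bochner formula and the Cauchy--Schwarz inequality give
$$\partial_v\partial_{\bar v}\log|\sigma|^2\ge-\langle\Theta_{v\bar v}\sigma,\sigma\rangle/|\sigma|^2,$$
where $\Theta$ is the curvature of $\Omega_M^{\otimes m}$. The right-hand side is a sum of $m$ terms. The $l$-th term is the contraction of $R^h(v,\bar v,\cdot,\cdot)$ with the tensor obtained from $\sigma\otimes\bar\sigma/|\sigma|^2$ by tracing out all factors except the $l$-th. Each of these tensors is Hermitian, semipositive and of trace one. Diagonalize their average. For a decomposable $m$-form, each of them is $\frac1m\sum_{i\le m}e_i\otimes\bar e_i$.
\end{proof}

\section{Proof of Theorem \ref{crit}}\label{s3}

\subsection*{Setting}
Throughout this section $\tau=\tau(M,\omega)>0$. A nonzero holomorphic $2$-form would give an inclusion $\cO_M\subset\Omega_M^{\otimes2}$, and hence $\tau\le0$. So $H^{2,0}(M)=0$. By Kodaira's theorem \cite{Kod}, $M$ is projective and $w$ is an ample class in $N^1(M)_\R$.

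\subsection{A curve along which the tangent bundle has almost optimal slope}

\begin{proposition}\label{curve}
For every $c'\in(0,\tau)$ there are a smooth projective curve $C$ and a nonconstant morphism $f:C\to M$ with $\mu_{\min}(f^*T_M)>c'\deg f$.
\end{proposition}

\begin{proof}
Fix $c\in(c',\tau)$. By a \emph{model} we mean a birational morphism $\pi:M'\to M$ from a projective manifold. We keep the same symbol for a class and for its pull-back to a higher model. Choose a line bundle $A$ on $M$ such that $T_M\otimes A$ is globally generated, and $b>0$ such that $bw-c_1(A)$ is ample.

Let $\cL\subset\pi^*\Omega_M^{\otimes m}$ be an invertible subsheaf. The dual map $\pi^*(T_M\otimes A)^{\otimes m}\to\cL^{-1}\otimes\pi^*A^{\otimes m}$ is nonzero, and it is surjective if $\cL$ is a subbundle. Therefore
\begin{equation}\label{upper}
bmw-c_1(\cL)\ \text{ is pseudo-effective, and it is nef if $\cL$ is a subbundle.}
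\end{equation}

\smallskip\noindent{\bf Step 1. A family of classes with bounded volume.}
Let $\cP(M')$ be the set of classes
$$P=s\big(c_1(\cL)+cmw\big),\qquad s\in\Q_{\ge0},\quad m\ge1,\quad\cL\subset\pi^*\Omega_M^{\otimes m}\text{ invertible}.$$
These sets are stable under pull-back to higher models. They are also stable under addition, because
$$\cL_1^{\otimes l_1}\otimes\cL_2^{\otimes l_2}\subset\pi^*\Omega_M^{\otimes(l_1m_1+l_2m_2)} .$$

Suppose that $w+P$ is pseudo-effective and $s>0$. The map $\pi$ is an isomorphism outside a subset of $M$ of codimension at least two. So $\cL$ determines an invertible subsheaf of $\Omega_M^{\otimes m}$ with first Chern class $\pi_*c_1(\cL)$. The class $\pi_*c_1(\cL)+(cm+1/s)w$ is pseudo-effective, so \eqref{tau} gives $cm+1/s\ge\tau m$, that is, $sm\le1/(\tau-c)$. By \eqref{upper},
\begin{equation}\label{bounded}
w+P\preceq aw,\qquad\text{where }a=1+\frac{b+c}{\tau-c}.
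\end{equation}
This is also true for $s=0$. Hence the number
$$V=\sup\{\vol(w+P):\ M'\text{ a model},\ P\in\cP(M')\}$$
satisfies $w^n\le V\le a^nw^n$.

Let $0<\delta\le\min(1,w^n/2)$. By Lemma \ref{vol}(3) there are a model $\pi:M'\to M$, a class $P\in\cP(M')$ and an ample rational class $H$ on $M'$ with
$$H\preceq w+P,\qquad V-\delta<H^n\le V .$$
In particular $H^n\ge w^n/2$, and $H\preceq aw$ by \eqref{bounded}. Lemma \ref{vol}(1) gives
\begin{equation}\label{wH}
\frac{w^n}{2a}\le w\cdot H^{n-1}\le a^{n-1}w^n .
\end{equation}

\smallskip\noindent{\bf Step 2. The first variation of the volume.}
We claim that there is a constant $C_0$, independent of $\delta$, $M'$ and $H$, such that every subsheaf $\cF\subset\pi^*\Omega_M$ of rank $r\ge1$ satisfies
\begin{equation}\label{claim}
\big(c_1(\cF)+crw\big)\cdot H^{n-1}\le C_0\sqrt\delta .
\end{equation}

There is an injection $\det\cF\to\pi^*\Lambda^r\Omega_M\subset\pi^*\Omega_M^{\otimes r}$. After principalizing its ideal of zeros, we obtain on a higher model a line subbundle $\cL$ of the pull-back of $\Omega_M^{\otimes r}$ which contains the pull-back of $\det\cF$. On this model $H$ is nef. Put
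$$D=c_1(\cL)+crw,\qquad\eta=D\cdot H^{n-1}.$$
The left-hand side of \eqref{claim} is at most $\eta$, so we may assume $\eta\ge0$. Write $D=N_1-N_2$, where
$$N_1=(b+c)rw,\qquad N_2=brw-c_1(\cL).$$
Both classes are nef by \eqref{upper}. Since $\eta\ge0$, \eqref{wH} gives
$$N_2\cdot H^{n-1}\le N_1\cdot H^{n-1}\le n(b+c)a^{n-1}w^n\le2n(b+c)a^{n-1}H^n .$$
Let $K=2n^2(b+c)a^{n-1}+1$. Siu's inequality shows that $KH-N_i$ has positive volume, so $N_i\preceq KH$ for $i=1,2$. Consequently
$$H^{n-1-j}\cdot N_1^j\cdot N_2\le K^{j+1}V\qquad(0\le j\le n-1).$$
For $0<t\le1$, a second application of Siu's inequality yields
\begin{align*}
\vol(H+tD)&\ge(H+tN_1)^n-nt\,(H+tN_1)^{n-1}\cdot N_2\\
&\ge H^n+nt\eta-C_1t^2,\qquad\text{where }C_1=nK(1+K)^{n-1}V .
\end{align*}
If $t$ is rational, then $P+tD$ belongs to the set $\cP$ of the higher model, and $H+tD\preceq w+P+tD$. So $\vol(H+tD)\le V<H^n+\delta$. It follows that $nt\eta\le\delta+C_1t^2$ for rational $t\in(0,1]$, and by continuity for all $t\in(0,1]$. The choice $t=\sqrt\delta$ proves \eqref{claim} with $C_0=1+C_1$.

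\smallskip\noindent{\bf Step 3. Restriction to a curve.}
Choose $\delta$ so small that $C_0\sqrt\delta<(c-c')w^n/(2a)$. By \eqref{claim} and \eqref{wH},
$$\mu_{\min,H}(\pi^*T_M)\ge c\,w\cdot H^{n-1}-C_0\sqrt\delta>c'\,w\cdot H^{n-1}.$$
Let $C\subset M'$ be the curve given by Lemma \ref{slope}(1), with $C=M'$ if $n=1$, and put $f=\pi|_C$. Then $\deg f=l^{n-1}w\cdot H^{n-1}>0$ and $\mu_{\min}(f^*T_M)>c'\deg f$.
\end{proof}

\subsection{Multiplying the curve}
The next proposition is the construction of free curves in \cite[Section 3]{JLR2}, with the numerical information that we need.

\begin{proposition}\label{frob}
Let $C$ be a smooth projective curve of genus $g$, let $c_0\in C$, and let $f:C\to M$ be a morphism. Let $\nu$ be a rational number with $0<\nu<\mu_{\min}(f^*T_M)$. For arbitrarily large integers $q$ there is a morphism $f_q:C\to M$ with $\deg f_q=q\deg f$ and
\begin{equation}\label{van}
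H^1\big(C,f_q^*T_M(-Nc_0)\big)=0\qquad\text{for all integers }0\le N\le\nu q-2g .
\end{equation}
\end{proposition}

\begin{proof}
Choose line bundles $A_1,\dots,A_\rho$ on $M$ whose classes span $N^1(M)_\R$. The data $M,C,c_0,f,A_i$ are defined over a finitely generated subring of $\C$. Let $S$ be its spectrum, and put $E=f^*T_M$. We shrink $S$ so that $M$ and $C$ extend to smooth projective $S$-schemes with geometrically connected fibres. By Lemma \ref{slope}(2) and the openness of ampleness, we may also assume that $\cO_{\PP(E)}(1)-\nu F$ is ample over $S$, where $F$ is the preimage of the section $c_0$.

Let $s\in S$ be a closed point. Its residue field is finite. Let $q\ge2g/\nu$ be a power of the cardinality of this field. The $q$-power Frobenius map $\mathrm{Fr}:C_s\to C_s$ is a morphism of degree $q$ over the residue field. Set $f'=f_s\circ\mathrm{Fr}$.

Over the algebraic closure of the residue field, a quotient line bundle $Q$ of $f'^*T_{M_s}=\mathrm{Fr}^*E_s$ defines a lift $C_s\to\PP(E_s)$ of $\mathrm{Fr}$. This lift is nonconstant, so ampleness gives $\deg Q>\nu q$. If $H^1(f'^*T_{M_s}(-Nc_0))\ne0$, Serre duality gives a nonzero map $f'^*T_{M_s}\to K_{C_s}(Nc_0)$. Its image is a quotient line bundle of degree at most $2g-2+N$. This is impossible for $N\le\nu q-2g$, so $f'$ satisfies \eqref{van}.

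Consider the subset $U\subset\Hom_S(C,M)$ where \eqref{van} holds and the pull-back of each $A_i$ has degree $q\deg f^*A_i$. It is open by semicontinuity, and it contains $[f']$. By the case $N=0$ of \eqref{van}, it is smooth over $S$. Its image is therefore a nonempty open subset of the integral scheme $S$, and so contains the generic point. Hence $U\times_S\Spec\C$ has a complex point, which is the required $f_q$.
\end{proof}

\subsection{Colliding the points}

\begin{proposition}\label{collide}
Let $C$ be a smooth projective curve of genus $g$, and let $k\ge2$ and $L\ge2g+1$ be integers. If a morphism $f:C\to M$ satisfies $H^1(C,f^*T_M(-kLc_0))=0$ for some $c_0\in C$, then $D_k(M,\omega)\le(\deg f)/L$.
\end{proposition}

\begin{proof}
Put $N=kL$, and let $\mathcal H$ be the connected component of $[f]$ in $\Hom(C,M)$. By semicontinuity, $H^1(f^*T_M(-p_1-\dots-p_N))=0$ for general $(p_\alpha)\in C^N$. For such points, $\mathcal H$ is smooth at $[f]$, and the evaluation map $\mathcal H\to M^N$ at $p_1,\dots,p_N$ has surjective differential at $[f]$. Hence
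\begin{equation}\label{dense}
\big\{\big(p_\alpha,f'(p_\alpha)\big)_{\alpha}:\ f'\in\mathcal H,\ p_1,\dots,p_N\in C\text{ distinct}\big\}\quad\text{is dense in }(C\times M)^N .
\end{equation}

Let $(z_i,x_i)_{1\le i\le k}$ be data as in Definition \ref{defD}. After a M\"obius transformation, all $z_i$ lie in $\C$. Choose distinct points $c_1,\dots,c_L\in C$. The divisor $c_1+\dots+c_L$ is base point free, so it is the divisor of zeros of a morphism $\xi:C\to\PP^1$ of degree $L$.

Put $Y=C\times\PP^1\times M$. The maps
$$(\mathrm{id},\xi/\lambda,f'):C\to Y,\qquad\lambda\in\C^*,\quad f'\in\mathcal H,$$
all have the same homology class $\beta$. Let $Z\subset Y^N$ be the image of the evaluation map of $\overline M_{g,N}(Y,\beta)$. It is closed by Lemma \ref{stable}. Together with \eqref{dense}, this shows that
\begin{equation}\label{inZ}
\big(p_\alpha,\xi(p_\alpha)/\lambda,y_\alpha\big)_{\alpha}\in Z\qquad\text{for all }\lambda\in\C^*,\ (p_\alpha)\in C^N,\ (y_\alpha)\in M^N .
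\end{equation}

Index the $N$ points by pairs $(j,i)$ with $1\le j\le L$ and $1\le i\le k$. The function $\xi$ is a local coordinate at each $c_j$. So for small $\lambda$ there are points $p_{ji}(\lambda)$ with $\xi(p_{ji}(\lambda))=\lambda z_i$, and they tend to $c_j$ as $\lambda\to0$. Apply \eqref{inZ} to these points, with $y_{ji}=x_i$, and let $\lambda\to0$. We obtain a stable map of genus $g$ and class $\beta$,
$$(\phi,u,F):\Sigma\to C\times\PP^1\times M,$$
whose image contains $(c_j,z_i,x_i)$ for all $i$ and $j$.

The map $\phi$ has degree one. Thus one component $\Sigma_0$ of $\Sigma$ is mapped isomorphically onto $C$, and all the others are contracted. Since $\Sigma$ has arithmetic genus $g$, the other components are smooth rational curves and the dual graph is a tree. So $\Sigma$ is obtained from $\Sigma_0$ by attaching rational trees at distinct points, and each fibre of $\phi$ is a point or one of these trees.

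Let $\Sigma_j=\phi^{-1}(c_j)$. The image of $\Sigma_j$ under $(u,F)$ contains every $(z_i,x_i)$. As $z_1\ne z_2$, the fibre $\Sigma_j$ is a rational tree on which $u$ has positive degree. The $L$ trees $\Sigma_j$ are disjoint and $u$ has total degree $L$, so $u$ has degree exactly one on each. Thus every $(u,F)|_{\Sigma_j}$ is an interpolant. Finally,
$$\sum_{j=1}^L\deg F|_{\Sigma_j}\le\deg F=\deg f,$$
so one of these interpolants has degree at most $(\deg f)/L$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[\bf Proof of Theorem \ref{crit}]
Let $0<c'<\tau$, and let $f:C\to M$ be given by Proposition \ref{curve}. Choose a rational number $\nu$ with $c'\deg f<\nu<\mu_{\min}(f^*T_M)$. Apply Proposition \ref{collide} to the map $f_q$ of Proposition \ref{frob}, with $q$ large and $L=\lfloor(\nu q-2g)/k\rfloor$. Letting $q\to\infty$ gives
$$D_k(M,\omega)\le\lim_{q\to\infty}\frac{q\deg f}{\lfloor(\nu q-2g)/k\rfloor}=\frac{k\deg f}\nu<\frac k{c'} .$$
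Letting $c'\to\tau$, we get $D_k(M,\omega)\le k/\tau$. The case $k=2$ shows that $M$ is rationally chain connected. Being smooth, it is rationally connected \cite{KMM}.

Now suppose that $T_M$ is globally generated. Every interpolant gives a $k$-pointed stable map of genus zero to $\PP^1\times M$, by marking preimages of the points $(z_i,x_i)$ and stabilizing. Only finitely many classes have degree at most $D_k=D_k(M,\omega)$. So for one of them the evaluation map onto $(\PP^1\times M)^k$ is surjective. By Lemma \ref{stable}, graphs of morphisms $\PP^1\to M$ are dense in this moduli space. Hence there is an irreducible component $\mathcal H$ of $\Hom(\PP^1,M)$, consisting of maps of degree at most $D_k$, such that $\mathcal H\times(\PP^1)^k\to(\PP^1\times M)^k$ is dominant.

By generic smoothness, for general $f\in\mathcal H$ the sections of $f^*T_M$ take arbitrary values at $k$ general points. Thus every summand of $f^*T_M$ has degree at least $k-1$. Let $\cL,m,t$ be as in \eqref{tau}. For general $f$ the map $f^*\cL\to f^*\Omega_M^{\otimes m}$ is nonzero, so $\deg f^*\cL\le-m(k-1)$. The curves in $\mathcal H$ cover $M$, so they have nonnegative degree on $c_1(\cL)+tw$. This gives $t\deg f\ge m(k-1)$, and therefore $\tau\ge(k-1)/D_k$.
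\end{proof}

\section{Proof of Theorem \ref{main}, Corollary \ref{cor} and Theorem \ref{herm}}\label{s4}

In this section we bound $\tau$ from below by the maximum principle. The lemma below belongs to the circle of vanishing theorems in \cite{Yang} and \cite[Section 5]{ZZ}. A curvature condition covering both the Ricci and the holomorphic sectional curvature is also used in \cite{DS}.

\begin{lemma}\label{max}
Let $(M,\omega)$ be a compact K\"ahler manifold, $h$ a Hermitian metric on $T_M$, and $c\in\R$. Suppose that for every $x\in M$, every $h$-unitary basis $e_i$ at $x$, and all $a_i\ge0$ with $\sum a_i=1$, there is a vector $v$ at $x$ with
$$|v|_\omega=1,\qquad\sum_ia_iR^h(v,\bar v,e_i,\bar e_i)\ge c .$$
Then $\tau(M,\omega)\ge c$.
\end{lemma}

\begin{proof}
Let $\cL,m,t$ be as in \eqref{tau}. By the $\pp$-lemma, $\cL$ has a singular metric whose curvature current is at least $-t\omega$. Let $\sigma$ be a local generator of $\cL$, with squared norm $e^{-\psi}$ in this metric, and let $\rho$ be a local potential of $\omega$. Then $\psi+t\rho$ is plurisubharmonic.

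The expression $\psi+\log|\sigma|_h^2$ does not depend on the choice of $\sigma$. It defines an upper semicontinuous function on $M$ which is not identically $-\infty$. Let it attain its maximum $\Lambda$ at $x$. Then $\sigma(x)\ne0$, and near $x$ we have
$$\psi+t\rho\le\Lambda-\log|\sigma|_h^2+t\rho,$$
with equality at $x$. By the sub-mean value inequality on small discs centred at $x$, the smooth function on the right has semipositive complex Hessian at $x$. This means that $\partial_v\partial_{\bar v}\log|\sigma|_h^2\le t$ for every $v$ at $x$ with $|v|_\omega=1$. Lemma \ref{bochner} and the hypothesis now give $mc\le t$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
Let $\mathcal A$ be the compact space of pairs $(x,A)$, where $A$ is a semipositive Hermitian endomorphism of $T_{M,x}$ of trace one. If $A$ has eigenvalues $a_i$ in a unitary basis $e_i$, put
$$\Phi(x,A)=\sum_{i,j}a_ia_jR_{j\bar ji\bar i}-\frac{n+1}n .$$
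This is a continuous function on $\mathcal A$. Since $\sum a_i^2\ge1/n$, Lemma \ref{average} shows that $\Phi\ge0$. It also shows that $\Phi(x,A)=0$ only if $A=\mathrm{Id}/n$ and $x$ lies in the closed set
$$Z=\{x\in M:\ H_\omega\equiv2\text{ at }x\}.$$
As $\sum a_j=1$, some index $j$ satisfies $\sum_ia_iR_{j\bar ji\bar i}\ge(n+1)/n$. Lemma \ref{max}, applied to the K\"ahler metric itself, gives $\tau\ge(n+1)/n$. The bound $D_k\le nk/(n+1)$ follows from Theorem \ref{crit}.

For $(\PP^n,\omega_{FS})$, the inclusion $K_{\PP^n}\subset\Omega^{\otimes n}$ gives $\tau\le(n+1)/n$, so $\tau=(n+1)/n$. By Theorem \ref{crit}, the integer $D_k$ lies between $n(k-1)/(n+1)$ and $nk/(n+1)$. This interval has length less than one, so $D_k=\lfloor nk/(n+1)\rfloor$. This proves (1).

It remains to prove (2). If $Z=M$, the universal cover of $M$ is $(\PP^n,\omega_{FS})$ by \cite[Chapter IX, Theorem 7.9]{KN}. Every automorphism of $\PP^n$ has a fixed point, so $(M,\omega)\cong(\PP^n,\omega_{FS})$.

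Suppose then that $Z\ne M$. Choose a smooth function $\chi$ with mean value one and support in $M\setminus Z$, and solve $\tr_\omega\im\pp\varphi=1-\chi$. The continuous function $\Psi(x,A)=\sum_ja_j\varphi_{j\bar j}$ equals $1/n$ on the zero set of $\Phi$. By compactness there are $s,\delta>0$ such that $\Phi+s\Psi\ge\delta$ on $\mathcal A$. Hence for each $(x,A)$ some index $j$ satisfies
$$\sum_ia_iR_{j\bar ji\bar i}+s\varphi_{j\bar j}\ge\frac{n+1}n+\delta .$$
Let $h$ be the K\"ahler metric multiplied by $e^{-s\varphi}$. The basis $e_i'=e^{s\varphi/2}e_i$ is $h$-unitary, and the left-hand side above equals $\sum_ia_iR^h(e_j,\bar e_j,e_i',\bar e_i')$. Lemma \ref{max} gives $\tau\ge(n+1)/n+\delta$, and (2) follows from Theorem \ref{crit}.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cor}]
We may assume that the given points are distinct. Take the image in $M$ of an interpolant given by Theorem \ref{main}, with $k=n+1$ or $k=2$. This gives both area bounds, and Theorem \ref{main}(2) lowers the first one unless $(M,\omega)\cong(\PP^n,\omega_{FS})$. In $\PP^n$, a connected curve of degree $d$ spans a linear space of dimension at most $d$. So a connected curve through $n+1$ linearly independent points has area at least $2\pi n$.
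\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{herm}]
Let $a_i\ge0$ with $\sum a_i=1$. In case (1), for any unitary basis we have $\sum_j\sum_ia_iR_{j\bar ji\bar i}=\sum_ia_i\Ric_{i\bar i}\ge n+1$. So the hypothesis of Lemma \ref{max} holds with $c=(n+1)/n$ and $v=e_j$ for some $j$.

In case (2), for any $h$-unitary basis we have $\sum_{i,j}a_ia_jR^h_{j\bar ji\bar i}\ge\beta/n$. So $\sum_ia_iR^h_{j\bar ji\bar i}\ge\beta/n$ for some $j$. Since $|e_j|_\omega\le1$, the hypothesis of Lemma \ref{max} holds with $c=\beta/n$ and $v=e_j/|e_j|_\omega$. In both cases we conclude by Theorem \ref{crit}.
\end{proof}

\section{Proof of Theorem \ref{integral}}\label{s5}

Here an integral inequality replaces the maximum principle. The integration by parts goes back to Demailly \cite{Dem} and is used in \cite[Proposition 3.1]{ZZ}. We apply it to a form normalized to have unit length, so that no weight multiplies the curvature.

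\begin{proposition}\label{degree}
Let $(M,\omega)$ be a compact K\"ahler manifold of dimension $n$. Every coherent subsheaf $\cF\subset\Omega_M$ of rank $r\ge1$ satisfies
$$c_1(\cF)\cdot w^{n-1}\le-\frac{r(r+1)}{2n}\,\bar\kappa\,w^n .$$
\end{proposition}

\begin{proof}
Principalize the ideal of zeros of $\det\cF\to\Lambda^r\Omega_M$. We obtain a modification $\pi:M'\to M$, with $M'$ smooth, and a line subbundle $\cL\subset\pi^*\Lambda^r\Omega_M$ containing $\pi^*\det\cF$. We write $\omega$ also for $\pi^*\omega$. Let $\eta$ be a local generator of $\cL$, and put $u=\log|\eta|^2$, the norm being taken in $\pi^*\Lambda^r\Omega_M$. Regard $\eta$ as a holomorphic $r$-form on $M'$. Then
$$\theta=\im\pp u,\qquad\Xi=(\im)^{r^2}e^{-u}\eta\wedge\bar\eta$$
are globally defined smooth forms on $M'$, and $\theta$ represents $-2\pi c_1(\cL)$. Therefore
\begin{equation}\label{chern}
-c_1(\cF)\cdot w^{n-1}\ge\frac1{(2\pi)^n}\int_{M'}\theta\wedge\omega^{n-1}=\frac1{n(2\pi)^n}\int_{M'}(\tr_\omega\theta)\,\omega^n .
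\end{equation}

Consider the dense Zariski open set where $\pi$ is an isomorphism and $\cF$ is a subbundle. At each of its points, choose a unitary coframe with $\eta=|\eta|\,e^1\wedge\dots\wedge e^r$. By Lemmas \ref{bochner} and \ref{average},
\begin{equation}\label{hor}
\sum_{j\le r}\theta_{j\bar j}\ge\sum_{i,j\le r}R_{j\bar ji\bar i}\ge\frac{r(r+1)}2\,\kappa .
\end{equation}
If $r=n$, this and \eqref{chern} finish the proof. If $r<n$, the remaining part of the trace is given by
$$\Big(\sum_{j>r}\theta_{j\bar j}\Big)\frac{\omega^n}{n!}=\theta\wedge\Xi\wedge\frac{\omega^{n-r-1}}{(n-r-1)!} .$$
Put $\gamma=\partial\eta-\partial u\wedge\eta$. Since $\eta$ is holomorphic, we have $\bar\partial(e^{-u}\eta\wedge\bar\eta)=(-1)^re^{-u}\eta\wedge\bar\gamma$. Differentiating once more gives
$$\im\pp\,\Xi=(\im)^{(r+1)^2}e^{-u}\gamma\wedge\bar\gamma-\theta\wedge\Xi .$$
The first term on the right is globally defined, and its product with $\omega^{n-r-1}$ is nonnegative because $\gamma$ is an $(r+1,0)$-form. By Stokes' theorem,
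$$\int_{M'}\theta\wedge\Xi\wedge\omega^{n-r-1}\ge0 .$$
Together with \eqref{hor}, this yields $\int_{M'}(\tr_\omega\theta)\,\omega^n\ge\frac{r(r+1)}2\int_M\kappa\,\omega^n$. The proposition follows from \eqref{chern}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{integral}]
Suppose that $\sigma$ is a nonzero holomorphic $2$-form, of generic rank $2l$. Let $\cF\subset\Omega_M$ be the saturation of the image of $\sigma:T_M\to\Omega_M$. It has rank $2l$ and is a subbundle outside a set of codimension at least two. The form $\sigma^l$ is therefore a nonzero section of $\det\cF$. Hence $c_1(\cF)\cdot w^{n-1}\ge0$, which contradicts Proposition \ref{degree}. So $H^{2,0}(M)=0$, the manifold $M$ is projective, and $w$ is an ample real class.

Since $(r+1)/2\ge1$ and $\bar\kappa>0$, Proposition \ref{degree} gives $\mu_{\max,w}(\Omega_M)\le-\bar\kappa w^n/n$. Let $\cL,m,t$ be as in \eqref{tau}. By Lemma \ref{slope}(3),
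$$0\le\big(c_1(\cL)+tw\big)\cdot w^{n-1}\le\Big(t-\frac{m\bar\kappa}n\Big)w^n .$$
Thus $\tau\ge\bar\kappa/n$, and Theorem \ref{crit} completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BM} F. Bogomolov and M. McQuillan, \emph{Rational curves on foliated varieties}, in: Foliation theory in algebraic geometry, Springer, 2016, 21--51.

\bibitem{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun and T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013), 201--248.

\bibitem{Cam} F. Campana, \emph{Orbifold slope-rational connectedness}, arXiv:1607.07829.

\bibitem{CDP} F. Campana, J.-P. Demailly and T. Peternell, \emph{Rationally connected manifolds and semipositivity of the Ricci curvature}, in: Recent advances in algebraic geometry, Cambridge Univ. Press, 2015, 71--91.

\bibitem{DS} V. Datar and H. Seshadri, \emph{Volume comparison and rigidity for positive holomorphic sectional curvature}, arXiv:2608.15850.

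\bibitem{Dem} J.-P. Demailly, \emph{On the Frobenius integrability of certain holomorphic $p$-forms}, in: Complex geometry (G\"ottingen, 2000), Springer, 2002, 93--98.

\bibitem{DGX} Y.-H. Du, B. Guo and S.-Y. Xie, \emph{Analytic construction of rational curves on Fano manifolds}, arXiv:2609.11612.

\bibitem{FWYY} J. Fan, M. Wang, X. Yang and S.-T. Yau, \emph{Existence of Hermitian metrics with prescribed Hermitian-Yang-Mills tensors II}, arXiv:2604.02679.

\bibitem{FP} W. Fulton and R. Pandharipande, \emph{Notes on stable maps and quantum cohomology}, Proc. Sympos. Pure Math. 62, Part 2, Amer. Math. Soc., 1997, 45--96.

\bibitem{Gou} F. Gounelas, \emph{Free curves on varieties}, Doc. Math. 21 (2016), 287--308.

\bibitem{GKP} D. Greb, S. Kebekus and T. Peternell, \emph{Movable curves and semistable sheaves}, Int. Math. Res. Not. (2016), no. 2, 536--570.

\bibitem{HW} G. Heier and B. Wong, \emph{On projective K\"ahler manifolds of partially positive curvature and rational connectedness}, Doc. Math. 25 (2020), 219--238.

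\bibitem{JLR1} E. Jovinelly, B. Lehmann and E. Riedl, \emph{Optimal bounds in bend-and-break}, preprint, 2025.

\bibitem{JLR2} E. Jovinelly, B. Lehmann and E. Riedl, \emph{Free curves and fundamental groups}, with an appendix by A. J. de Jong, arXiv:2510.27031.

\bibitem{KST} S. Kebekus, L. Sol\'a Conde and M. Toma, \emph{Rationally connected foliations after Bogomolov and McQuillan}, J. Algebraic Geom. 16 (2007), 65--81.

\bibitem{KN} S. Kobayashi and K. Nomizu, \emph{Foundations of differential geometry II}, Interscience, 1969.

\bibitem{Kod} K. Kodaira, \emph{On K\"ahler varieties of restricted type}, Ann. of Math. 60 (1954), 28--48.

\bibitem{Kol} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem{KMM} J. Koll\'ar, Y. Miyaoka and S. Mori, \emph{Rationally connected varieties}, J. Algebraic Geom. 1 (1992), 429--448.

\bibitem{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

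\bibitem{LZZ} C. Li, C. Zhang and X. Zhang, \emph{Mean curvature positivity and rational connectedness}, arXiv:2112.00488.

\bibitem{LSWZ} Y. Li, H. Sun, Z. Wang and X. Zhou, \emph{Disc functionals and rational curves}, arXiv:2611.30833.

\bibitem{Mat22} S. Matsumura, \emph{On projective manifolds with semi-positive holomorphic sectional curvature}, Amer. J. Math. 144 (2022), 747--777.

\bibitem{Mat25} S. Matsumura, \emph{Fundamental groups of compact K\"ahler manifolds with semi-positive holomorphic sectional curvature}, arXiv:2502.00367.

\bibitem{MR} V. B. Mehta and A. Ramanathan, \emph{Semistable sheaves on projective varieties and their restriction to curves}, Math. Ann. 258 (1982), 213--224.

\bibitem{Mori} S. Mori, \emph{Projective manifolds with ample tangent bundles}, Ann. of Math. 110 (1979), 593--606.

\bibitem{Roy} H. L. Royden, \emph{The Ahlfors--Schwarz lemma in several complex variables}, Comment. Math. Helv. 55 (1980), 547--558.

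\bibitem{Tsu} Y. Tsukamoto, \emph{On K\"ahlerian manifolds with positive holomorphic sectional curvature}, Proc. Japan Acad. 33 (1957), 333--335.

\bibitem{Yang} X. Yang, \emph{RC-positivity, rational connectedness and Yau's conjecture}, Camb. J. Math. 6 (2018), 183--212.

\bibitem{YZ} X. Yang and F. Zheng, \emph{On real bisectional curvature for Hermitian manifolds}, Trans. Amer. Math. Soc. 371 (2019), 2703--2718.

\bibitem{Yau} S.-T. Yau, \emph{Problem section}, in: Seminar on differential geometry, Ann. of Math. Stud. 102, Princeton Univ. Press, 1982, 669--706.

\bibitem{Zh} S. Zhang, \emph{Positive holomorphic sectional curvature on rational surfaces}, arXiv:2606.23333.

\bibitem{ZZ} S. Zhang and X. Zhang, \emph{On the structure of compact K\"ahler manifolds with nonnegative holomorphic sectional curvature}, arXiv:2311.18779.

\end{thebibliography}

\end{document}
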